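\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=purple,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sdeg}{\operatorname{sdeg}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\IMM}{\mathrm{IMM}}

\title{Homogenization and $O(\log d)$-Depth Simulation of\\ Algebraic Formulas via Rounded Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the degree-$d$ homogeneous component of an algebraic formula of size $s$ has a homogeneous formula of size $s^{1+\eps}d^{O(\log d)}$, for every fixed $\eps>0$ and over every field. Homogenization therefore has polynomial cost up to degree $2^{O(\sqrt{\log s})}$. The range known before was $d=O(\log s)$, due to Raz (JACM'13). The transformation preserves monotonicity and syntactic multilinearity, and among such transformations the factor $d^{O(\log d)}$ is optimal.

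The theorem and its proof answer two open questions.
\begin{itemize}
\item The elementary symmetric polynomial $S_n^k$ has monotone formulas of size $n^{1+\eps}k^{O(\log k)}$. Hrube\v{s} and Yehudayoff (Comput.\ Complexity'11) asked whether $\poly(n)\,k^{O(\log k)}$ is possible. The known lower bound is $n\,k^{\Omega(\log k)}$.
\item Over a field with more than $d^2$ elements, every size-$s$ formula for a polynomial of degree $d$ can be converted to size $s^{1+\eps}$ and depth $O(\log d)$. Fournier, Limaye, Malod, Srinivasan, and Tavenas (CCC'23) raised this question and answered it for homogeneous formulas and for $d=O(\log s)$. Over smaller fields our size bound has an extra factor $d^{O(\log^* d)}$.
\end{itemize}

The proof carries the precision-boosting recursion of Cheng, Huang, and Wu (2026) from numbers to polynomials, with degree in the role of precision. Its main step records the degree of each parse tree in floating-point arithmetic.
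\end{abstract}

\section{Introduction}
\label{sec:intro}

Brent, Kuck, and Maruyama proved that an algebraic formula of size $s$ can be rebuilt with depth $O(\log s)$ and polynomial size~\cite{BKM73,Bre74}. For circuits one can do better when the output has low degree $d$. At a cost polynomial in $s$ and $d$, a circuit can be made homogeneous~\cite{Str73} and its depth can be brought down to $O(\log d)$~\cite{VSBR83}. Both constructions reuse intermediate results, which a formula cannot do. How much of them survives for formulas is a basic question. Several lower bound methods apply to homogeneous or shallow computations~\cite{NW96,LST21}, and they need such a transformation to reach the general model.

\begin{definition}[Algebraic Formula]
Let $R$ be a commutative semiring. A \emph{formula} over $R$ is an ordered rooted tree. Each leaf is labelled $c$ or $cx$, where $c\in R$ and $x$ is a variable. Each internal gate is a sum of unbounded fan-in or a product of fan-in two. The \emph{size} $|F|$ is the number of leaves. Scalars commute with everything, and the variables may be commuting or noncommuting. A formula over $\mathbb R_{\ge0}$ is \emph{monotone}.
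\end{definition}

\begin{definition}[Syntactic Degree and Homogeneity]
The \emph{syntactic degree} is $0$ at a leaf $c$ and $1$ at a leaf $cx$. It is added at product gates and maximized at sum gates. A formula is \emph{homogeneous} if the children of each sum gate have equal syntactic degrees; every gate then computes a homogeneous polynomial. It is \emph{quasi-homogeneous} if its syntactic degree is polynomially bounded in the degree of its output.
\end{definition}

The circuit constructions give homogeneous formulas of size $s^{O(\log d)}$~\cite{Hya79,VSBR83}. Raz~\cite{Raz13} obtained size $O\bigl(s\binom{D+d+1}{d}\bigr)$ for fan-in-two formulas of depth $D$. After balancing, this is polynomial for $d=O(\log s)$. Fournier, Limaye, Srinivasan, and Tavenas~\cite{FLST24} showed that in characteristic zero the general bound improves superpolynomially whenever $d=s^{o(1)}$. They also obtained such a saving without the restriction on $d$ when the result need only be quasi-homogeneous. To our knowledge, polynomial size was not known for either task in the range $\omega(\log s)\le d\le s^{o(1)}$.

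The standard test case is the elementary symmetric polynomial
\[
S_n^k=\sum_{i_1<\dots<i_k}x_{i_1}\cdots x_{i_k},
\]
the degree-$k$ component of $\prod_{i=1}^n(1+x_i)$. For $n\ge2k$, its monotone formulas~\cite{SS80} and its homogeneous multilinear formulas~\cite[Theorem~1]{HY11} have size at least $n\,k^{\Omega(\log k)}$. The monotone upper bound of Hrube\v{s} and Yehudayoff~\cite{HY11} is polynomial for $k=O(\log n)$, but it is $n^{O(\log\log n)}$ already at $k=\log^2n$. The first of their two closing questions asks whether monotone size $\poly(n)\,k^{O(\log k)}$ is possible. They reached size $n\,k^{O(\log k)}$ with homogeneous formulas that use cancellation. Shpilka~\cite{Shp25} reached it with monotone formulas, but for a polynomial whose nonzero coefficients are slightly perturbed.

A second question concerns depth. Fournier, Limaye, Malod, Srinivasan, and Tavenas~\cite{FLMST23} asked whether a size-$s$ formula for a degree-$d$ polynomial can always be converted to depth $O(\log d)$ and size $\poly(s)$. They proved this for formulas of syntactic degree $\poly(d)$. Through Raz's theorem they also obtained it for general formulas with $d=O(\log s)$. The difficulty for general formulas is that gates may compute terms of degree up to $s$ which cancel only later.

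Our method comes from a different subject. Cheng, Huang, and Wu~\cite{CHW26}, following Cheng and Wang~\cite{CW24}, approximate the numerical value of a positive arithmetic circuit by a shallow Boolean circuit. They keep approximations at many precisions and improve them by a first-order correction, discarding the quadratic remainder. A potential that combines depth and precision pays for the whole recursion. We use a symbolic, higher-order form of this recursion.

\subsection{Our Results}

Throughout, $0<\eps\le1$ is fixed, and constants in $O_\eps(\cdot)$ depend only on $\eps$. All results hold for both commuting and noncommuting variables.

\paragraph{Homogenization.}

\begin{theorem}[Homogenization of Formulas]
\label{thm:hom}
Let $F$ be a formula of size $s$ over a commutative semiring, and let $d\ge2$. The degree-$d$ homogeneous component of $F$ has a homogeneous formula of size
\[
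s^{1+\eps}\,d^{O_\eps(\log d)}
\]
and depth $O_\eps(\log d)$. If $F$ is monotone or syntactically multilinear, so is the new formula.
\end{theorem}

The size is polynomial for $d\le2^{O(\sqrt{\log s})}$. In this range, superpolynomial lower bounds for homogeneous formulas and for general formulas are equivalent.

\begin{corollary}
\label{cor:sym}
For $2\le k\le n$, the polynomial $S_n^k$ has a monotone, homogeneous, syntactically multilinear formula of size $n^{1+\eps}k^{O_\eps(\log k)}$.
\end{corollary}

This answers the question of Hrube\v{s} and Yehudayoff. With the lower bound above, it shows that for $n\ge2k$ the monotone formula size of $S_n^k$ is polynomial in $n$ exactly when $k\le2^{O(\sqrt{\log n})}$. Applied to $\prod_{i\le2d}(1+x_i)$, the same lower bound shows that Theorem~\ref{thm:hom} fails with $\poly(s)\,d^{o(\log d)}$ in place of its size bound.

The theorem also has a consequence in high degree. Let $\IMM_{n,n}$ be the $(1,1)$ entry of a product of $n$ matrices of dimension $n$ whose entries are distinct variables.

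\begin{corollary}
\label{cor:imm}
If $\IMM_{n,n}$ has a formula of size $n^c$, where $c=c(n)\ge1$, then it has a homogeneous formula of size $n^{O(\sqrt{c\log n})}$.
\end{corollary}

Hence a homogeneous lower bound of $n^{\omega(\sqrt{\log n})}$ for $\IMM_{n,n}$ would separate formulas from algebraic branching programs. The same argument with Raz's theorem requires $n^{\omega(\log n/\log\log n)}$. Moreover, a homogeneous lower bound of $n^{\Omega(\log n)}$ would give $n^{\Omega(\log n)}$ for general formulas.

\paragraph{Quasi-homogenization and depth reduction.}

If a little slack in the degree is allowed, the cost is polynomial for every $d$.

\begin{theorem}[Quasi-Homogenization]
\label{thm:quasi}
Let $P$ be a polynomial of degree $d\ge2$ with a formula of size $s$ over a field $K$. Then $P$ has a formula of syntactic degree at most $d^{1+\eps}$, depth $O_\eps(\log d)$, and size
\[
s^{1+\eps}d^{O_\eps(1)}\quad\text{if }|K|>d^{1+\eps},
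\qquad\qquad
s^{1+\eps}d^{O_\eps(\log^*d)}\quad\text{for every }K.
\]
\end{theorem}

\begin{theorem}[Depth Reduction for General Formulas]
\label{thm:depth}
Let $P$ be a polynomial of degree $d\ge2$ with a formula of size $s$ over a field $K$. If $|K|>d^2$, then $P$ has a formula of size at most $s^{1+\eps}$ and depth $O_\eps(\log d)$. Over every field, it has a formula of size at most $s^{1+\eps}$ and depth $O_\eps(\log d\cdot\log^*d)$.
\end{theorem}

Over all infinite fields, and all finite fields with more than $d^2$ elements, this answers the question of~\cite{FLMST23} and matches the depth known for circuits.

\paragraph{What remains open.}
We do not obtain polynomial-size homogenization in all degrees. In particular, the second question of~\cite{HY11}, whether $S_{2n}^n$ has polynomial-size homogeneous formulas, is not addressed. We also do not know how to remove the $\log^*d$ over small finite fields.

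\subsection{Technical Overview}

After balancing, we may assume that $F$ has depth $D=O(\log s)$. Raz's construction splits each gate into its components of degrees $0,\dots,d$. Its cost is the number of nonincreasing degree sequences along a path, about $\binom{D+d}{d}$. This is polynomial as long as there are only $O(D)$ possible values. We will replace the degrees by $O(D)$ coarser labels.

\paragraph{Degree as precision.}
Say that a polynomial approximates a gate to precision $t$ if the two agree below degree $t$. Let $y_a,y_b$ approximate the children of a product gate to precision $t$, and let $y_a+e_a$ and $y_b+e_b$ approximate them to precision $2t$. Then
\begin{equation}
\label{eq:first-order}
y_ay_b+e_ay_b+y_ae_b
\end{equation}
approximates the gate to precision $2t$, because the discarded term $e_ae_b$ has no monomial below degree $2t$. This is the one-layer case of the correction in~\cite{CHW26}. It suits formulas because each high-precision part is used once and only low-precision parts are copied. Every copy is thus paid for by a drop in precision, much as each recursive call in~\cite{CHW26} is paid for by a drop in the potential.

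Iterating \eqref{eq:first-order} keeps the parse trees of small Strahler number, as in the description of Newton's method by Esparza, Kiefer, and Luttenberger~\cite{EKL10}. The result has polynomial size. However, its syntactic degree can be as large as $\binom{D}{\lfloor\log d\rfloor}$, which is superpolynomial in $d$ when $\log d=o(D)$.

\paragraph{Higher-order corrections from rounded degrees.}
We insert $m$ precision levels into every doubling. Concretely, we label each parse tree by its degree as computed in floating-point arithmetic, with relative precision $1/m$ and rounding downward. The case $m=1$ gives \eqref{eq:first-order}. A label never exceeds the true degree, so keeping the trees with label at most $d$ keeps every monomial of degree at most $d$. Each product gate loses a factor of at most $1+1/m$, so the trees we keep have degree at most $d\,e^{D/m}$. There are $O(m\log d)$ labels. The choice $m\approx D/\log d$ gives syntactic degree $\poly(d)$ and $O(D)$ labels at the same time.

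\paragraph{Controlling the size.}
Rounding creates a difficulty that exact degrees do not have. A large label is unchanged when any sufficiently small label is added to it, so a subformula may be paired with many partners. We group the pairs by their larger label. Each subformula is then used at most three times, and at most once if the label does not drop. The path counting of~\cite{Raz13,HY11} now gives polynomial size.

\paragraph{Refining to exact degrees.}
Once the syntactic degree is $\poly(d)$, the construction of~\cite{FLMST23} lowers the depth to $O(\log d)$. We then round a second time, on the shallow formula. A constant $m$ now gives syntactic degree $d^{1+\eps}$, and the unwanted terms above degree $d$ can be removed by interpolation. With $m=d$ the labels are exact, and we get a homogeneous formula at cost $d^{O(\log d)}$ without any subtraction.

\section{Preliminaries}
\label{sec:prelim}

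\paragraph{Notation.}
Logarithms are binary unless written $\ln$, and $\log^*d$ is the number of logarithms needed to bring $d$ down to at most $1$. We use the same letter for a formula and its polynomial. The degree-$j$ component of $F$ is $H_j[F]$, and $F\equiv_dG$ means that $H_j[F]=H_j[G]$ for all $j\le d$. The subformula at gate $v$ is $F_v$. We write $\sdeg(F)$ for the syntactic degree. The \emph{product-depth} $\pd(F)$ is the largest number of product gates on a path.

\subsection{Formulas and Parse Trees}

A formula is \emph{binary} if its sums have fan-in two. Splitting or merging sum gates changes neither size nor product-depth. After adjacent sums are merged, the depth is at most $2\pd(F)+1$, so it suffices to bound product-depth.

Multiplying a formula by a scalar only relabels leaves: pass the scalar to all children of a sum and to one child of a product. We allow an \emph{empty formula}, which has size zero and computes $0$. Empty summands are omitted, a product with an empty factor is empty, and a sum with one summand is that summand.

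\begin{definition}[Parse Tree]
A \emph{parse tree} of $F$ is obtained by starting at the root and keeping one child of each sum gate and both children of each product gate. Its \emph{value} is the product of its leaf labels from left to right. Its \emph{word} is the sequence of variables in that product, and its \emph{degree} is the length of the word. Let $W(F)$ be the set of words of the parse trees of $F$.
\end{definition}

A formula computes the sum of the values of its parse trees. Its syntactic degree is the largest length of a word in $W(F)$, and it is homogeneous exactly when all these words have the same length. It is \emph{syntactically multilinear} if the two children of each product gate have no variable in common, or equivalently if no word in $W(F)$ repeats a variable. Thus a transformation from $F$ to $G$ with $W(G)\subseteq W(F)$ preserves syntactic multilinearity and does not raise the syntactic degree.

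\subsection{Four Transformations}

We use four auxiliary lemmas. The first three are known. The fourth adapts Jung's recursion~\cite{Jun85} for the Boolean evaluation of arithmetic formulas. Since we need control of $W$, all four are proved in Section~\ref{sec:lemmas}. The first two hold over every commutative semiring.

\begin{lemma}[Balancing \cite{BCE95,BB94}]
\label{lem:balance}
Every formula $F$ has an equivalent binary formula $F'$ of size at most $|F|^{1+\eps}$ and depth at most $2^{2+1/\eps}\log|F|$, with $W(F')=W(F)$.
\end{lemma}

\begin{lemma}[Depth Reduction for Small Syntactic Degree \cite{FLMST23}]
\label{lem:flmst}
If $\sdeg(F)\le\Delta$ and $\Delta\ge2$, then $F$ has an equivalent formula $F'$ of size at most $\Delta|F|^{1+\eps}$ and product-depth $O_\eps(\log\Delta)$, with $W(F')=W(F)$.
\end{lemma}

\begin{lemma}[Interpolation]
\label{lem:interp}
Let $G$ be a formula over a field $K$, with $\sdeg(G)\le\Delta<|K|$. For every $d$, the polynomial $\sum_{j\le d}H_j[G]$ has a formula $G'$ of size at most $(\Delta+1)|G|$, with $\pd(G')\le\pd(G)$ and $W(G')\subseteq W(G)$.
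\end{lemma}

\begin{lemma}[Descent to a Subfield]
\label{lem:descent}
Let $E$ be an extension of degree $k\ge2$ of a finite field $K$. Let $G$ be a formula over $E$ with $\pd(G)\le D$ whose polynomial has coefficients in $K$. Then $G$ has an equivalent formula $G'$ over $K$ of size $|G|\,2^{O((D+\log k)\log^*k)}$, with $\pd(G')\le D$ and $W(G')\subseteq W(G)$.
\end{lemma}

\section{Truncation with Polynomial Syntactic Degree}
\label{sec:trunc}

All our results rest on the following theorem.

\begin{theorem}[Truncation of Formulas]
\label{thm:trunc}
Let $F$ be a formula of size $s$ over a commutative semiring, and let $d\ge2$. There is a formula $G\equiv_dF$ with $W(G)\subseteq W(F)$ and
\[
|G|\le s^{1+\eps}d^{O_\eps(1)},\qquad
\sdeg(G)\le d^{O_\eps(1)},\qquad
\pd(G)=O_\eps(\log d).
\]
\end{theorem}

Section~\ref{sec:labels} defines the labels, Section~\ref{sec:construction} gives the recursion and bounds its error, and Section~\ref{sec:size} bounds the size and completes the proof.

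\subsection{Floating-Point Degree Labels}
\label{sec:labels}

For an integer $m\ge1$, define the set of \emph{labels}
\[
\Lambda_m=\{0,1,\dots,2m-1\}\cup\{a2^e: a,e\in\mathbb Z,\ m\le a<2m,\ e\ge1\}.
\]
For $\beta,\gamma\in\Lambda_m$, let $\beta\oplus\gamma$ be the largest label that is at most $\beta+\gamma$.

\begin{lemma}
\label{lem:labels}
Let $\alpha,\beta,\gamma\in\Lambda_m$, and let $d\ge1$ be an integer.
\begin{enumerate}
\item $\beta\oplus\gamma\le\beta+\gamma\le(1+1/m)(\beta\oplus\gamma)$. If $\beta\oplus\gamma<2m$, then $\beta\oplus\gamma=\beta+\gamma$.
\item $\beta\oplus\gamma\ge\max\{\beta,\gamma\}$ and $\alpha\oplus\alpha=2\alpha$.
\item For fixed $\alpha$ and $\gamma$, at most two labels $\beta\ge\gamma$ satisfy $\beta\oplus\gamma=\alpha$.
\item At most $m(1+\log d)$ labels lie in $[1,d]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\beta+\gamma<2m$, the sum is itself a label. Otherwise it lies in $[a2^e,(a+1)2^e)$ for some $m\le a<2m$ and $e\ge1$, and then $\beta\oplus\gamma=a2^e\ge2m$. Finally, $(a+1)/a\le1+1/m$.

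(2) The larger operand is a label not exceeding the sum, and $\Lambda_m$ is closed under doubling.

(3) If $\alpha<2m$, then $\beta=\alpha-\gamma$ by (1). Otherwise write $\alpha=a2^e$ with $m\le a<2m$ and $e\ge1$. Then $\beta\in[\alpha-\gamma,\alpha-\gamma+2^e)$. Since $\beta\ge\gamma$, we also have $\beta\ge\alpha/2\ge m2^{e-1}$. Every label that is at least $m2^{e-1}$ is a multiple of $2^{e-1}$, and the interval contains two such multiples.

(4) Cover $[1,d]$ by $1+\lfloor\log d\rfloor$ intervals $[t,2t)$ with $t$ a power of two. If $t<m$, the interval contains fewer than $m$ integers. If $t\ge m$, each label in it belongs to one of the $m$ sequences $(a2^e)_{e\ge0}$ with $m\le a<2m$, and each sequence meets it at most once.
\end{proof}

\subsection{Recursive Construction and Error Analysis}
\label{sec:construction}

Fix a formula $F$ and an integer $m\ge1$. The \emph{label} $\lambda(T)$ of a parse tree $T$ is computed from the leaves upward. A leaf $c$ has label $0$ and a leaf $cx$ has label $1$. A sum gate passes on the label of its chosen child. A product gate combines the labels of its children by $\oplus$.

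\paragraph{Construction.}
For each gate $v$ and label $\alpha$ we define a formula $F_v^\alpha$. If $v$ is a leaf, $F_v^\alpha$ is that leaf when $\alpha$ is its label and is empty otherwise. If $v$ is a sum gate, $F_v^\alpha$ is the sum of $F_u^\alpha$ over the children $u$ of $v$. If $v$ is a product gate with left child $a$ and right child $b$, then
\begin{equation}
\label{eq:rec}
F_v^\alpha=
\sum_{\beta}F_a^\beta\times\Biggl(\sum_{\substack{\gamma\le\beta\\ \beta\oplus\gamma=\alpha}}F_b^\gamma\Biggr)
+\sum_{\gamma}\Biggl(\sum_{\substack{\beta<\gamma\\ \beta\oplus\gamma=\alpha}}F_a^\beta\Biggr)\times F_b^\gamma .
\end{equation}
Only labels $\beta,\gamma\le\alpha$ occur, by Lemma~\ref{lem:labels}(2). We drop the subscript when $v$ is the root, and we put
\[
F^{\le d}=\sum_{\alpha\in\Lambda_m,\ \alpha\le d}F^\alpha .
\]

\paragraph{Correctness.}

\begin{lemma}
\label{lem:correct}
Suppose $\pd(F)\le D$, and let $d\ge1$. Then $F^{\le d}\equiv_dF$, and
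\[
W(F^{\le d})\subseteq W(F),\qquad \pd(F^{\le d})\le D,\qquad \sdeg(F^{\le d})\le d\,e^{D/m}.
\]
If $m=d$, then the summand $F^d$ is a homogeneous formula for $H_d[F]$.
\end{lemma}

\begin{proof}
Each ordered pair $(\beta,\gamma)$ with $\beta\oplus\gamma=\alpha$ is represented exactly once in \eqref{eq:rec}. By induction on $v$, the parse trees of $F_v^\alpha$ therefore correspond bijectively to the parse trees of $F_v$ with label $\alpha$, and corresponding trees have the same sequence of leaves. The same induction gives $\pd(F_v^\alpha)\le\pd(F_v)$.

Next, a parse tree $T$ with at most $p$ product gates on each path satisfies
\begin{equation}
\label{eq:error}
\lambda(T)\le\deg T\le(1+1/m)^p\lambda(T).
\end{equation}
This holds at leaves and is unchanged at sum gates. At a product gate whose subtrees have labels $\beta$ and $\gamma$, induction and Lemma~\ref{lem:labels}(1) give
\[
\beta\oplus\gamma\le\beta+\gamma\le\deg T\le(1+1/m)^{p-1}(\beta+\gamma)\le(1+1/m)^p(\beta\oplus\gamma).
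\]
By the left inequality in \eqref{eq:error}, $F^{\le d}$ retains every parse tree of degree at most $d$. Hence $F^{\le d}\equiv_dF$. By the right inequality, each retained tree has degree at most $d(1+1/m)^D\le d\,e^{D/m}$.

Finally, suppose $\lambda(T)<2m$. By Lemma~\ref{lem:labels}(2), every label inside $T$ is below $2m$, so no rounding occurs and $\lambda(T)=\deg T$. For $m=d$, this and \eqref{eq:error} show that $\lambda(T)=d$ if and only if $\deg T=d$.
\end{proof}

\subsection{Size and Depth}
\label{sec:size}

\begin{lemma}
\label{lem:size}
Suppose $\pd(F)\le D$, and let $L$ be the number of labels in $[1,d]$. For every real $\theta>0$,
\[
|F^{\le d}|\le|F|\,(1+\theta)^{D+1}(1+3/\theta)^L.
\]
\end{lemma}

\begin{proof}
Let $u$ be a child of a product gate $v$. We first show that the right side of \eqref{eq:rec} uses $F_u^\mu$ at most three times if $\mu<\alpha$, and at most once if $\mu=\alpha$.

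The formula $F_u^\mu$ occurs at most once outside parentheses. Its occurrences inside parentheses are paired with distinct labels $\nu\ge\mu$ satisfying $\nu\oplus\mu=\alpha$. There are at most two of these, by Lemma~\ref{lem:labels}(3). Now let $\mu=\alpha$. By Lemma~\ref{lem:labels}(2), an occurrence inside parentheses forces $\nu=\alpha$ and $\alpha=2\alpha$, so $\alpha=0$. In that case \eqref{eq:rec} is just $F_a^0\times F_b^0$. This proves the bounds.

List the labels up to $d$ as $0=\alpha_0<\alpha_1<\dots<\alpha_L$, and put $z=1+3/\theta$. Fix a leaf $\ell$ of $F$. For a gate $v$ on the path from $\ell$ to the root, let $N(v,i)$ be the number of copies of $\ell$ in $F_v^{\alpha_i}$. Let $p(v)$ be the number of product gates on this path up to and including $v$. We claim that
\[
N(v,i)\le(1+\theta)^{p(v)}z^i .
\]
This holds for $v=\ell$, and a sum gate changes neither side. At a product gate $v$ whose child on the path is $u$,
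\[
N(v,i)\le N(u,i)+3\sum_{j<i}N(u,j)
\le(1+\theta)^{p(u)}z^i\Bigl(1+\frac3{z-1}\Bigr)
=(1+\theta)^{p(v)}z^i .
\]
Now sum the claim at the root over all $i\le L$ and all leaves $\ell$, using $\sum_{i\le L}z^i\le z^L\cdot z/(z-1)=z^L(1+\theta/3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
If $s=1$, take $G=F$. Otherwise fix the constants
\[
\eta=\eps/7,\qquad c=2^{2+1/\eta},\qquad \theta=\frac{\eta}{2c},\qquad z=1+\frac3\theta .
\]
Lemma~\ref{lem:balance} gives a formula $B$ equivalent to $F$, of size at most $s^{1+\eta}$ and product-depth $D\le c\log s$. Construct $B^{\le d}$ with
\[
m=\left\lceil\frac{\eta\log s}{2\log z\cdot\log d}\right\rceil .
\]

\smallskip\noindent\textit{(1) Size.}
We have $(1+\theta)^{D+1}\le2e^{\theta D}\le2s^\eta$. By Lemma~\ref{lem:labels}(4),
\[
L\le2m\log d\le\frac{\eta\log s}{\log z}+2\log d,
\qquad\text{so}\qquad
z^L\le s^\eta d^{2\log z}.
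\]
Lemma~\ref{lem:size} gives $|B^{\le d}|\le2s^{1+3\eta}d^{2\log z}$.

\smallskip\noindent\textit{(2) Syntactic degree.}
Since $D/m\le(2c\log z/\eta)\log d$, Lemma~\ref{lem:correct} gives $\sdeg(B^{\le d})\le\Delta$ for some $2\le\Delta\le d^{O_\eps(1)}$. It also gives $B^{\le d}\equiv_dF$ and $W(B^{\le d})\subseteq W(F)$.

\smallskip\noindent\textit{(3) Depth.}
Apply Lemma~\ref{lem:flmst} to $B^{\le d}$ with parameter $\eta$, and call the result $G$. It has the same polynomial and the same words as $B^{\le d}$. Its product-depth is $O_\eps(\log d)$. Its size is at most $s^{(1+3\eta)(1+\eta)}d^{O_\eps(1)}$, and $(1+3\eta)(1+\eta)\le1+7\eta=1+\eps$.
\end{proof}

\section{Homogenization via a Second Rounding}
\label{sec:hom}

The formula of Theorem~\ref{thm:trunc} has product-depth $O_\eps(\log d)$. On such a formula we can afford much finer labels.

\subsection{Trading Size for Syntactic Degree}

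\begin{theorem}[Refined Truncation]
\label{thm:refine}
There is a constant $C$, depending only on $\eps$, with the following property. For every formula $F$ of size $s$ over a commutative semiring and all integers $d\ge2$ and $m\ge1$, there is a formula $G\equiv_dF$ with $W(G)\subseteq W(F)$ and
\[
|G|\le s^{1+\eps}(2m)^{C\log d},\qquad
\sdeg(G)\le d^{1+C/m},\qquad
\pd(G)\le C\log d .
\]
If $m=d$, then $G$ has a summand that is a homogeneous formula for $H_d[F]$.
\end{theorem}

\begin{proof}
Let $A$ be the formula given by Theorem~\ref{thm:trunc}, and put $D=\pd(A)=O_\eps(\log d)$. Take $G=A^{\le d}$, constructed with the given $m$. All claims except the size bound follow from Lemma~\ref{lem:correct}, because $d\,e^{D/m}=d^{1+O_\eps(1)/m}$. For the size, use Lemma~\ref{lem:size} with $\theta=m$ and $L\le2m\log d$:
\[
|G|\le|A|\,(1+m)^{D+1}(1+3/m)^{2m\log d}
\le|A|\,(2m)^{D+1}e^{6\log d}
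\le s^{1+\eps}(2m)^{O_\eps(\log d)}. \qedhere
\]
\end{proof}

For example, $m=\lceil C\log d\rceil$ gives syntactic degree at most $2d$ with size $s^{1+\eps}d^{O_\eps(\log\log2d)}$.

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Apply Theorem~\ref{thm:refine} with $m=d$ and take the homogeneous summand. Its size is at most $s^{1+\eps}(2d)^{C\log d}$, and its product-depth is at most $C\log d$. It is a formula over the same semiring, so monotonicity is preserved. Its words belong to $W(F)$, so syntactic multilinearity is preserved.
\end{proof}

\subsection{Consequences for Explicit Polynomials}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
The formula $\prod_{i=1}^n(1+x_i)$ has size $2n$ and is monotone and syntactically multilinear. Its degree-$k$ component is $S_n^k$. Apply Theorem~\ref{thm:hom}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:imm}]
Divide and conquer gives a homogeneous formula of size $n^{O(\log n)}$, which suffices if $c\ge\log n$. So assume $1\le c<\log n$, and put $b=\lfloor2^{\sqrt{c\log n}}\rfloor$. Then $2\le b\le n$ and $\log b\ge\frac12\sqrt{c\log n}$.

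For $1\le r\le b$, every entry of a product of $r$ generic matrices has a formula of size at most $n^c$. Indeed, set the other $n-r$ matrices in $\IMM_{n,n}$ to the identity and rename variables. By Theorem~\ref{thm:hom} with $\eps=1$, each such entry has a homogeneous formula of size at most
\[
S=n^{2c}b^{O(\log b)}=n^{O(c)} .
\]
A homogeneous formula stays homogeneous when all its variables are replaced by homogeneous formulas of one common degree. By induction on $j$, every entry of a product of $rb^j$ matrices, with $1\le r\le b$, has a homogeneous formula of size at most $S^{j+1}$.

Write $n=\sum_{j=0}^hr_jb^j$ in base $b$, where $h+1\le3\sqrt{(\log n)/c}$. Split the $n$ matrices into at most $h+1$ consecutive groups, whose lengths are the nonzero numbers $r_jb^j$. Then $\IMM_{n,n}$ is a sum of at most $n^h$ products, each containing one entry from the product of each group. This formula is homogeneous, and its size is at most $n^h(h+1)S^{h+1}=n^{O(\sqrt{c\log n})}$.
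\end{proof}

\section{Quasi-Homogenization and Depth Reduction}
\label{sec:depth}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Apply Theorem~\ref{thm:refine} with $m=\lceil C/\eps\rceil$. This gives a formula $G\equiv_dP$ of size $s^{1+\eps}d^{O_\eps(1)}$, product-depth $O_\eps(\log d)$, and syntactic degree at most $d^{1+\eps}$. Since $P$ has degree $d$, we have $P=\sum_{j\le d}H_j[G]$. If $|K|>d^{1+\eps}$, Lemma~\ref{lem:interp} gives the required formula.

Otherwise $K$ is finite. Let $E$ be its extension of degree $k=\lceil3\log d\rceil$, so that $|E|>d^{1+\eps}$. Lemma~\ref{lem:interp} gives a formula for $P$ over $E$ with the bounds just stated. Lemma~\ref{lem:descent} turns it into a formula over $K$. This multiplies the size by $d^{O_\eps(\log^*d)}$ and respects the bounds on product-depth and syntactic degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Put $g=1$ if $|K|>d^2$, and $g=\log^*d$ otherwise. Theorem~\ref{thm:quasi} with parameter $\eps/2$ gives depth $O_\eps(\log d)$ and size at most $s^{1+\eps/2}d^{C'g}$, where $C'$ depends only on $\eps$. If $d^{C'g}\le s^{\eps/2}$, we are done. Otherwise $\log s=O_\eps(g\log d)$. Then Lemma~\ref{lem:balance}, applied to the original formula, gives size at most $s^{1+\eps}$ and depth $O_\eps(g\log d)$.
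\end{proof}

\section{Proofs of the Transformation Lemmas}
\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
We follow Bonet and Buss~\cite{BB94}. Make $F$ binary, and put $s=|F|$ and $q=2^{1/\eps}\ge2$. We prove by induction on $s$ that size $s^{1+\eps}$ and depth $4q\ln s$ suffice. The case $s=1$ is immediate.

For $s\ge2$, choose a lowest gate $v$ with $|F_v|>(1-1/q)s$. It is not a leaf, and $r=s-|F_v|$ is less than $s/q$. Consider the product gates strictly above $v$, and their children off the path to $v$. Let $A$ be the ordered product of those lying to the left of the path, and $B$ the ordered product of those lying to the right. Let $Z$ be obtained from $F$ by making $F_v$ empty. Separating the parse trees that contain $v$ from the others gives
\[
F=A\times F_v\times B+Z,
\]
where absent pieces are omitted. Both sides have the same words. Also $|A|+|B|\le r$ and $|Z|\le r$.

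Apply induction to $A$, $B$, $Z$, and the two children of $v$. Each has size at most $(1-1/q)s$. The resulting depth is at most $4+4q\ln((1-1/q)s)\le4q\ln s$. The resulting size is at most
\[
|F_v|s^\eps+2r(s/q)^\eps=(|F_v|+r)s^\eps=s^{1+\eps}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flmst}]
The argument is that of~\cite{FLMST23}, arranged to give products of fan-in two directly. Fix an integer $\delta\ge1$. We claim that if $A$ is binary of depth at most $j\delta$, with $j\ge0$ an integer, and $\sigma=\max\{1,\sdeg(A)\}$, then there is an equivalent formula $A'$ with
\[
W(A')=W(A),\qquad |A'|\le|A|\sigma^\delta,\qquad \pd(A')\le3\log\sigma+2j .
\]
We use induction on $|A|$. If $A$ is a leaf or has syntactic degree zero, a single leaf suffices. Otherwise $j\ge1$.

\smallskip\noindent\textit{(1) Expansion.}
Call a gate \emph{inner} if it is not a leaf, its distance from the root is less than $\delta$, and its syntactic degree exceeds $\sigma/2$. The root is inner. Walk down from the root as follows. At an inner sum gate, move to either child. At an inner product gate, move to a fixed child of largest syntactic degree, and call the other child a \emph{side}. Stop at the first gate that is not inner, and call it an \emph{end}.

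There are at most $2^\delta$ walks. Every side has syntactic degree at most $\sigma/2$. The ends and sides are the roots of disjoint proper subformulas. By distributivity, $A$ is a sum with one term per walk, namely the product of its end and its sides in their left-to-right order. In each term, absorb the factors of syntactic degree zero as scalars, and replace the other factors by induction. A term with no remaining factor is a scalar leaf. These steps preserve the words.

\smallskip\noindent\textit{(2) Size.}
An end $e$ occurs once and contributes at most $|A_e|\sigma^\delta$ leaves. A side $u$ that is not absorbed occurs at most $2^\delta$ times and contributes at most $2^\delta|A_u|(\sigma/2)^\delta=|A_u|\sigma^\delta$ leaves. The total is at most $|A|\sigma^\delta$.

\smallskip\noindent\textit{(3) Product-depth.}
The remaining factors of a term have syntactic degrees $\sigma_1,\dots,\sigma_r\ge1$ with $\sum_i\sigma_i\le\sigma$. We multiply them along an order-preserving binary tree that places factor $i$ at depth at most $\log(\sigma/\sigma_i)+2$, as in the Gilbert--Moore code~\cite{GM59}. To obtain this tree, lay intervals of lengths $\sigma_i/\sigma$ consecutively in $[0,1)$. The $i$th contains a dyadic interval of length $2^{-\lceil\log(\sigma/\sigma_i)\rceil-1}$. Take the tree formed by these disjoint dyadic intervals and their ancestors, and contract its unary nodes.

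If $\sigma_i\le\sigma/2$, a path through factor $i$ contains at most
\[
\log(\sigma/\sigma_i)+2+3\log\sigma_i+2j\le3\log\sigma+2j
\]
product gates. Any other factor is an end that is a leaf or lies at distance $\delta$ from the root. It has depth at most $(j-1)\delta$, so the count is at most $\log(\sigma/\sigma_i)+2+3\log\sigma_i+2(j-1)\le3\log\sigma+2j$. This proves the claim.

\smallskip
The lemma is trivial if $|F|\le1$. Otherwise apply Lemma~\ref{lem:balance} with parameter $\eps/2$, obtaining size at most $|F|^{1+\eps/2}$ and depth $O_\eps(\log|F|)$. Use the claim with $\delta=\lceil\eps\log|F|/(2\log\Delta)\rceil$. Then $\Delta^\delta\le\Delta|F|^{\eps/2}$, and we may take $j=O_\eps(\log\Delta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
This is the standard argument, due to Ben-Or for $S_n^k$ (see~\cite{HY11}). For $a\in K$, replacing each variable $x$ by $ax$ only relabels leaves, and it yields $\sum_{j\le\Delta}a^jH_j[G]$. Choose $\lfloor\Delta\rfloor+1$ distinct values of $a$. The Vandermonde matrix is invertible, so every $H_j[G]$ is a linear combination of the corresponding copies of $G$. The same is then true of $\sum_{j\le d}H_j[G]$.
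\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
Write $E=K[y]/(f)$ with $\deg f=k$. A polynomial $A$ over $E$ has a unique lift $\widetilde A(y)=\sum_{i<k}A_{(i)}y^i$, where $y$ is a central indeterminate and the \emph{coordinates} $A_{(i)}$ are polynomials over $K$. Our target is the coordinate $G_{(0)}=G$.

\smallskip\noindent\textit{(1) Small extensions.}
Coordinates of leaves are leaves, and coordinates of sums are sums of coordinates. A coordinate of $A\times B$ is a $K$-linear combination of the $k^2$ products $A_{(i)}\times B_{(i')}$. So every coordinate of $G$ has a formula over $K$ of size at most $k^{2D}|G|$, with no larger product-depth and no new words. We use this when $k\le7$.

\smallskip\noindent\textit{(2) Passing to a smaller extension.}
Let $k\ge8$. Put $h=\lceil\log k\rceil$, $N=2k^2$, and $k'=\lceil\log N\rceil<k$. Let $E'$ be the extension of $K$ of degree $k'$, which has at least $N$ elements. We show by induction on $j$ that if $A$ is a formula over $E$ with $\pd(A)\le jh$, then every coordinate of $A$ has a formula over $E'$ of size at most $(Nk)^j|A|$, with product-depth at most $\pd(A)$ and words in $W(A)$.

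For $j=0$, the formula is a sum of leaves and the statement is clear. For $j\ge1$, let $A_1,\dots,A_r$ be the maximal subformulas of product-depth at most $(j-1)h$. They partition the leaves, and $A=T(A_1,\dots,A_r)$ for a tree $T$ of sums and products with product-depth at most $h$. The polynomial
\[
Q(y)=T\bigl(\widetilde A_1(y),\dots,\widetilde A_r(y)\bigr)
\]
has degree at most $2^h(k-1)<N$ in $y$, and $\widetilde A=Q\bmod f$. Each coordinate of $A$ is therefore a $K$-linear combination of the coefficients of $Q$ in $y$. By interpolation, it is an $E'$-linear combination of $N$ values $Q(a)$ with $a\in E'$.

To compute $Q(a)$, replace each input $A_l$ of $T$ by $\sum_{i<k}a^i(A_l)_{(i)}$, using the formulas given by induction. The total size is at most $Nk\,(Nk)^{j-1}|A|$. The product-depth does not increase, and no new words appear.

\smallskip\noindent\textit{(3) Iteration.}
Since $Nk\le2^{4h}$, step (2) with $j=\lceil D/h\rceil$ gives a formula for the same polynomial over $E'$, larger by a factor of at most $2^{4(D+h)}$. Each repetition replaces $k$ by $\lceil1+2\log k\rceil$. After $O(\log^*k)$ repetitions the extension degree is at most $7$, and step (1) finishes the proof.
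\end{proof}

\paragraph{Statement on the Use of AI.}
The results and the text of this paper were produced by an AI system. The proofs have not been formally verified.

\end{document}
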